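# Uniqueness for the weighted $p$-Laplace equation from an arbitrary boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and $1<p<\infty$, $p\ne2$. We prove that the weight in the weighted $p$-Laplace equation is determined by Dirichlet and Neumann data on one arbitrarily small boundary patch. The weights need only finitely many derivatives and satisfy no smallness or structural condition. The main tool is a Runge approximation theorem for the nonlinear equation.

## 1. Introduction

Throughout, $n\ge3$, $1<p<\infty$ and $p\neq2$. A *$C^m$ weight* is a positive function $\gamma\in C^m(\mathbb R^n)$. Put
$$J(\xi)=|\xi|^{p-2}\xi,\qquad \mathcal A u=-\operatorname{div}(\gamma J(\nabla u)).$$
A *solution*, or $\gamma$-solution, is a weak solution of $\mathcal Au=0$.

Let $\Omega\subset\mathbb R^n$ be bounded, open and connected. Let $\Gamma\subset\partial\Omega$ be a nonempty relatively open $C^\infty$ hypersurface with $\Omega$ locally on one side. Nothing is assumed about the rest of $\partial\Omega$. The local Dirichlet-to-Neumann (DN) map is
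$$\langle\Lambda^\Gamma_\gamma f,\varphi\rangle=\int_\Omega\gamma J(\nabla u^f)\cdot\nabla\varphi,\qquad f,\varphi\in C_c^\infty\big(\mathbb R^n\setminus(\partial\Omega\setminus\Gamma)\big),$$
where $u^f\in f+W_0^{1,p}(\Omega)$ is the solution in $\Omega$.

### Previous results

The DN map determines the weight and its gradient at the boundary [SZ, Br]. Ordered weights were studied in [GKS]. Cârstea and Feizmohammadi [CF] proved uniqueness for smooth weights in the plane. For $n\ge3$ they treated weights constant in one direction and a class of analytic weights.

Lin and Lin [LL] proved local rigidity at the unit weight, and at weights constant in one direction, from one linearization of the full DN map. The strongest result I know for $n\geq3$ is that of the preprint [U], which I quote from its abstract: the DN map determines a smooth positive weight on a smooth bounded domain.

### New results

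There is a finite integer $m=m(n,p)$ for which the following two theorems hold.

**Theorem 1.** *If $\gamma_1,\gamma_2$ are $C^m$ weights and $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$, then $\gamma_1=\gamma_2$ in $\Omega$.*

The result quoted from [U] is the case $\Gamma=\partial\Omega$, $\gamma_i\in C^\infty$. Theorem 1 confines both inputs and measurements to an arbitrary patch, needs only finite smoothness, and allows an arbitrary inaccessible boundary. Unlike [LL], it uses the nonlinear map and not just one linearization.

**Theorem 2 (nonlinear Runge approximation).** *Let $\gamma$ be a $C^m$ weight. Let $B\subset N\subset G$ be bounded open sets such that $B$ meets every component of $N$. Suppose $u\in W^{1,p}_0(G)$ and $\operatorname{supp}\mathcal Au$ is a compact subset of $N$. Then there are $u_j\in W_0^{1,p}(G)$, with $\operatorname{supp}\mathcal Au_j$ compact in $B$, such that $u_j\to u$ and $\nabla u_j\to\nabla u$ in $L^p(G\setminus N)$.*

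We use neither [U] nor the recently announced solution of the smooth anisotropic Calderón problem [A]. A direct application of [A] would need data supported in $\Gamma$ whose solutions have no critical points for either weight. We allow arbitrary critical sets and do not use unique continuation.

The idea is as follows. Theorem 2 gives solutions whose gradient is huge on a prescribed thin set and tiny away from it. Such a set acts as a perfect conductor if $p>2$ and as an insulator if $p<2$. Conducting wires measure interior values of linearized solutions, and insulating walls isolate flux tubes. Clarkson's inequalities transfer this information to the other weight, in the spirit of Lamperti's work on $L^p$ isometries [La].

### Standard facts

We use the comparison principle and the following results.

* **Regularity** [DB, To, Li]. Solutions of $\mathcal Au\in L^\infty$ satisfy interior $C^{1,\alpha}$ estimates. Bounded solutions satisfy such estimates up to a smooth boundary portion carrying $C^{1,1/2}$ data. Where $\nabla u\ne0$, linear elliptic theory gives higher regularity.
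* **Liouville's theorem.** A $C^4$ conformal map on a connected open subset of $\mathbb R^n$ is Möbius. If it fixes a piece of hypersurface pointwise and preserves its sides, it is therefore the identity.
* **Krein's uniqueness theorem for strings** (see [KW]). A positive continuous function $\mu$ on $[t_-,t_+]$ is determined by the numbers
$$\min\Big\{\int_{t_-}^{t_+}(\alpha'^2+\lambda\mu\alpha^2)\,dt:\ \alpha(t_-)=1,\ \alpha(t_+)=0\Big\},\qquad\lambda>0.$$
These are the reciprocals of the values of Krein's characteristic function.

Put $R(a,b)=|a+b|^p-|a|^p-pJ(a)\cdot b$. Then
$$R(a,b)\asymp(J(a+b)-J(a))\cdot b\asymp(|a|+|b|)^{p-2}|b|^2,\tag{1}$$
and $|J(a+b)-J(a)|\lesssim(|a|+|b|)^{p-2}|b|$. Distinguishing whether $|c|$ is small compared with $|b|$ gives
$$R(a,b+c)\le(1+\delta)R(a,b)+C_\delta R(a,c)\qquad(\delta>0).\tag{2}$$
Finally, let $\mathsf a(\xi)=I+(p-2)\xi\otimes\xi/|\xi|^2$. Where $\nabla u\neq0$,
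$$\mathcal Au=-\gamma|\nabla u|^{p-2}\mathcal N(u),\qquad \mathcal N(u)=\mathsf a(\nabla u):D^2u+\nabla\log\gamma\cdot\nabla u .$$

## 2. Runge approximation

Write $x=(x',y)$ with $y=x_n$.

**Lemma 3.** *For a bounded open set $O$ and a $C^m$ weight $\gamma$ there is $\ell>0$ with the following property. Let $t\in\mathbb R$, and let $K$ be relatively closed in $O$, with $K\cap\{y\ge t-\eta\}$ compact for some $\eta>0$. Let $u\in W^{1,p}(O)$ be a solution near $K\cap\{y\le t\}$. Then there are $u_j\in u+W_0^{1,p}(O)$ that are solutions near $K\cap\{y\le t+\ell\}$ and converge to $u$ in $W^{1,p}(O\cap\{y<t\})$.*

*Proof.* We attach a rapidly growing oscillatory solution to $u$ along $\{y=t\}$. We take $t=0$. In general one replaces $y$ by $y-t$ in the phase $Y$ and in the cutoffs, which does not affect $\ell$. Fix a ball $\mathfrak B\Supset O$.

All orders of expansion and differentiation below depend only on $n$ and $p$. This determines $m$.

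**Step 1: the model.** We use Wolff's solution [Wo]. In variables $(X,Z,Y)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$, define
$$d=1+(p-2)\cos^2\theta,\qquad \theta'(X)=\frac{p-1}{d},\qquad\theta(0)=0,$$
$$s=Y-\frac{(p-2)\sin^2\theta}{2(p-1)},\qquad V=e^s\sin\theta .$$
Then $\nabla V=e^s(\cos\theta,0,\sin\theta)$ and $\operatorname{div}J(\nabla V)=0$. Below, "periodic" means $2\pi$-periodic in $\theta$, and hence periodic in $X$. With $\mathsf a=\mathsf a(\nabla V)$, direct computation gives
$$\mathsf a\nabla s=\frac{p-1}{d}e_n,\qquad \mathsf a\nabla\theta\cdot\nabla\theta=\frac{(p-1)^2}{d},\qquad dX\,dY=\frac d{p-1}\,d\theta\,ds .$$
The linearization $L=e^{(2-p)s}\operatorname{div}(e^{(p-2)s}\mathsf a\nabla\,\cdot\,)$ of $\mathsf a(\nabla V):D^2V$ is therefore
$$L=\frac{p-1}{d}\big(\partial_s^2+(p-2)\partial_s-A\big),\qquad A=-(p-1)\partial_\theta^2-\frac d{p-1}\Delta_Z .\tag{3}$$
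The operator $A$ is uniformly elliptic, nonnegative and self-adjoint on $L^2(\mathbb R^{n-1},d\theta\,dZ)$.

Let $\mathcal P_\mu$ consist of the functions $e^{\mu Y}$ times a polynomial in $Y$ with smooth periodic coefficients in $X$. The description in $(s,\theta)$ is the same. We need three facts.

**(a)** $L\mathcal P_\mu=\mathcal P_\mu$. Indeed, on each Fourier mode in $\theta$, the bracket in (3) is a nonzero constant-coefficient differential operator in $s$. It is thus onto on $e^{\mu s}$ times polynomials. For all but finitely many modes it is invertible on polynomials of a given degree, with uniformly bounded inverse.

**(b)** On $e^s$ times periodic functions, $L=(p-1)^2d^{-1}(1+\partial_\theta^2)$. Its range on real functions of this form is the kernel of
$$\Pi f=\int_0^{2\pi}\frac d{p-1}e^{-s-i\theta}f\,d\theta .$$

**(c)** If $\psi,\beta$ are real affine functions and $c=\psi-i\beta$, then
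$$\Pi L(\psi V_X+\beta V_Y)=\pi p\,(c_Y+ic_X).$$
To see this, note that $\psi V_X+\beta V_Y=\operatorname{Re}(ce^{s+i\theta})$. We have $c_s=c_Y$ and $(p-1)c_\theta=\frac p2c_X+c_+e^{2i\theta}+c_-e^{-2i\theta}$ with constants $c_\pm$. The bracket in (3) thus sends $ce^{s+i\theta}$ to $e^s[p(c_Y+ic_X)e^{i\theta}+4ic_+e^{3i\theta}]$.

**Step 2: formal solutions.** For a small parameter $h$, set
$$X=x_1/h+\psi(x),\qquad Y=y/h+\beta(x),\qquad\psi=\sum_{j\geq0} h^j\psi_j,\qquad\beta=\sum_{j\geq0} h^j\beta_j .$$
On functions of $(x,X,Y)$, the derivative $h\partial_{x_i}$ acts as
$$\mathcal D_i=(\delta_{i1}+h\partial_i\psi)\partial_X+(\delta_{in}+h\partial_i\beta)\partial_Y+h\partial_{x_i}.$$

We first solve $h\mathcal N(h\Phi)=0$ formally on $\mathfrak B$. Here $\Phi=V+\sum_{j\ge1}h^jV_j$, and each $V_j(x,\cdot)$ is $e^s$ times a periodic function. The coefficient of $h^j$ is the sum of $LV_j$, terms already determined, and the expression $L(\psi V_X+\beta V_Y)$ for affine functions with gradients $\nabla\psi_{j-1}(x)$ and $\nabla\beta_{j-1}(x)$. By (b) and (c), the solvability condition is
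$$(\partial_y+i\partial_{x_1})(\psi_{j-1}-i\beta_{j-1})=\text{a known function}.$$
Solve this with a cutoff and the Cauchy transform, and then solve for $V_j$. Cut off $\psi_{j-1},\beta_{j-1},V_j$ outside $\mathfrak B$. These functions depend only on $\gamma$ and $\mathfrak B$.

Next, given smooth functions $g(x')$ and $q(x')$, we solve $h\mathcal N(g+h(\Phi+W))=0$ formally, with
$$W=\sum_{j\ge0}\sum_\nu h^jW_{j,\nu},\qquad W_{j,\nu}(x,\cdot)\in\mathcal P_{1-\nu}.$$
Here $\nu$ runs through the positive elements of the discrete set $\mathbb N_0+(p-1)\mathbb N_0$. Expand $\mathsf a$ about $\nabla V$ and use its homogeneity. The term of order $h^j$ in $\mathcal P_{1-\nu}$ is $LW_{j,\nu}$ plus terms involving only smaller indices. So (a) solves the equations recursively.

We may add the kernel element $c(x)e^{(2-p)s}$ to $W_{0,p-1}$, and we use this freedom to prescribe the flux. Put $W_0=\sum_\nu W_{0,\nu}$ and
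$$\mathcal J=J\big(\nabla g+\nabla_{X,Y}(V+W_0)\big).$$
The equation of order $h^0$ says that $\partial_X\mathcal J_1+\partial_Y\mathcal J_n=0$. Hence every term of $\mathcal J_n$ has zero $X$-mean, except the term in $\mathcal P_0$, whose mean is independent of $Y$. The kernel element changes that term by $c(2-p)(p-1)/d$. As $p\ne2$, we can choose $c(x)$ so that
$$\text{the $X$-mean of }\gamma\mathcal J_n\text{ equals }q.\tag{4}$$

**Step 3: an approximate solution.** Let $O_u$ be the open set where $u$ is a solution. Choose bounded open sets $\omega'\Subset\omega\subset\mathbb R^{n-1}$ and decrease $\eta$ so that
$$\overline\omega\times[-\eta,\eta]\subset O_u,\qquad K\cap\{|y|\le\eta\}\subset\omega'\times\mathbb R.$$
Let $\zeta_0(y)$ be a cutoff supported in $|y|<\eta/4$ and equal to $1$ near $0$. On $\omega\times(-\eta,0)$ put
$$v_0=u+\zeta_0(y)\big(g-u(\cdot,0)\big),$$
and put $v_0=u$ for $y\le-\eta/4$. Given $\delta>0$, choose $g$ close to $u(\cdot,0)$ in $C^1(\overline\omega)$, and $q$ uniformly close to $\gamma J_n(\nabla u)|_{y=0}$ on $\overline\omega$. We require the error in $q$, and the changes in $u$, $\nabla u$ and $\gamma J(\nabla u)$, to be at most $\delta$. From now on $h$ is small depending on these choices.

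Set
$$k=n+2,\quad\varepsilon=\frac1{2p},\quad\nu_0=\min(1,p-1),\quad M_1=\frac3{\nu_0},\quad\kappa=pM_1+4 .$$
We take $M_2>M_1$ and $M$ large depending on $n,p$, and truncate all series at $j,\nu\le M$. Put
$$(y_0,y_1,y_2)=(\varepsilon,M_1,M_2)\,h\log(1/h).$$
Let $\vartheta_\tau(y)=\vartheta((y-\tau)/h)$ be a smooth cutoff equal to $1$ for $y\le\tau-2h$ and to $0$ for $y\ge\tau-h$. For $y>0$ define
$$v_0=\vartheta_{y_2}g+h(1-\vartheta_{y_0})(\Phi+\vartheta_{y_2}W).$$
On $\mathfrak B$ we have the following estimates, also after applying up to $k+2$ derivatives $h\partial_x$:
$$v_0=h\Phi+O(h^3e^Y)\quad(y\ge y_1-h),\qquad h\mathcal N(v_0)=O(h^{\kappa+n}e^Y)\quad(y\ge y_0).\tag{5}$$
The first follows from $W=O(Y^Ce^{(1-\nu_0)Y})$. For the second, Taylor's formula gives the error $O(e^YY^C(h^M+e^{-MY}))$ when $y_0\le y\le y_2-2h$. For larger $y$, use $v_0=h\Phi+O(h^{\nu_0M_2}e^Y)$.

**Step 4: correction in the upper region.** Use $(\theta,Z,s)$ as coordinates, with $Z=(x_2,\dots,x_{n-1})/h$. Let $\mathbb S=\{0<s<T\}$, where $T=4\ell/h$. Norms $H^j(\mathbb S)$ refer to these coordinates. By (3) and (5), on $\mathfrak B\cap\{y\ge y_1-h\}$,
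$$\mathcal M(\rho):=\frac d{p-1}he^{-s}\mathcal N(v_0+he^s\rho)=\mathcal M(0)+P\rho+hE_h\rho+Q_h(\rho),$$
where
$$P=(\partial_s+\tfrac p2+\Lambda)(\partial_s+\tfrac p2-\Lambda),\qquad\Lambda=\big(A+\tfrac14(p-2)^2\big)^{1/2}.$$
The remainder $Q_h$ vanishes quadratically in the 2-jet of $\rho$, uniformly in $h$. The operator $E_h$ is linear of second order. For small $h$, the $C^k$ norms of its coefficients are bounded in terms of $\gamma$ and $\mathfrak B$ alone.

For real $\mu$, the operator $\partial_s+\mu$ has a right inverse on $L^2(0,T)$ of norm at most $\min(T,|\mu|^{-1})$, obtained by integrating from the appropriate end. The spectral theorem gives a right inverse $S$ of $P$, commuting with $\Lambda$, such that
$$\|(1+\Lambda)^2Sf\|_2+\|(1+\Lambda)\partial_sSf\|_2\le CT\|f\|_2 .$$
Commuting with $\Lambda$ and using the equation gives $\|S\|_{H^k\to H^{k+2}}\le CT$.

Let $\chi$ be a cutoff supported in $\mathfrak B\cap\{y_1-h<y<3\ell\}$, equal to $1$ on $O\cap\{y_1\le y\le2\ell\}$, with bounded derivatives $(h\partial_x)^\alpha\chi$. Fix $\ell$, depending only on $\gamma$ and $\mathfrak B$, so that $hS\chi E_h$ has norm at most $1/4$ on $H^{k+2}(\mathbb S)$. Define
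$$\mathcal F=\big\{F\in H^k(\mathbb S):\ \|F\|_{H^k}\le h^\kappa,\ \operatorname{supp}F\subset\overline\omega\times[y_2-2h,y_2-h]\big\}.$$
By (5), $\|\chi\mathcal M(0)\|_{H^k}\le h^\kappa$. Since $H^k$ is an algebra, for $F\in\mathcal F$ the equation
$$\rho=S\big(F-\chi(\mathcal M(0)+hE_h\rho+Q_h(\rho))\big)$$
is a contraction on a ball $\|\rho\|_{H^{k+2}}\le Ch^{\kappa-1}$. By uniqueness and Rellich's theorem, $F\mapsto\rho$ is weakly continuous.

Put $v=v_0+(1-\vartheta_{y_0})he^s\rho$. Then
$$\mathcal Av=\mu_vF\quad\text{on }O\cap\{y_1\le y\le2\ell\},\qquad\mu_v=-\frac{(p-1)\gamma|\nabla v|^{p-2}e^s}{hd}.\tag{6}$$

**Step 5: correction in the lower region.** Let
$$O_1=\big(\omega\times(-\eta,y_2)\big)\cup\big(O_u\cap\{y<-\eta/2\}\big).$$
By convex minimization there is a unique $w\in W_0^{1,p}(O_1)$ with $\mathcal A(v+w)=\mu_vF$ in $O_1$. We claim that, for $\varphi\in W_0^{1,p}(O_1)$,
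$$|\langle\mathcal Av-\mu_vF,\varphi\rangle|\lesssim\delta\|\nabla\varphi\|_{L^p(y<y_0+h)}+h^{M_1+1}\|\nabla\varphi\|_{L^p(y<y_1)}.\tag{7}$$

Let $\xi=\vartheta_{y_0+2h}$. The residual vanishes for $y>y_1$. For $y_0<y<y_1$ it is $O(h^{\kappa-2}e^{(p-1)s})=O(h^{M_1+2})$. This bounds its action on $(1-\xi)\varphi$. With $\sigma=\gamma J(\nabla v)$, its action on $\xi\varphi$ is
$$\int_{y<0}\sigma\cdot\nabla\varphi+\int_{y>0}\xi\sigma\cdot\nabla\varphi+\int\xi'\sigma_n\varphi .$$
Normalize $\|\nabla\varphi\|_{L^p(y<y_0+h)}=1$. Since $u$ is a solution, the first term is $\int q\,\varphi(\cdot,0)+O(\delta)$. The second is $o(1)$, because $|\sigma|\lesssim h^{-(p-1)\varepsilon}$ on a layer of thickness $O(h\log(1/h))$.

On $\operatorname{supp}\xi'$, take a periodic primitive in $X$ of the oscillating part of the flux. By (4),
$$\sigma_n=q+o(1)+h\partial_{x_1}\Psi,\qquad|\Psi|\lesssim h^{-(p-1)\varepsilon}.$$
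Integration by parts bounds the contribution of $\Psi$ by $Ch^{(p-1)(1/p-\varepsilon)}$. So the third term is $-\int q\,\varphi(\cdot,0)+o(1)$. This proves (7).

Put $I=\int_{O_1}(|\nabla v|+|\nabla w|)^{p-2}|\nabla w|^2$. If $p>2$, then $\|\nabla w\|_p\le I^{1/p}$. If $p<2$, then on any subset of $O_1$,
$$\|\nabla w\|_p\lesssim I^{1/p}+I^{1/2}\|\nabla v\|_p^{1-p/2}.$$
The norm $\|\nabla v\|_p$ is bounded independently of $\delta$ on $\{y<y_0+h\}$, and is $O(h^{-M_1})$ on $\{y<y_1\}$. Testing with $w$ and using (1) and (7) gives
$$I\lesssim\delta\,(I^{1/p}+I^{1/2}).\tag{8}$$
Thus $I\to0$ as $\delta\to0$. In particular we may assume $I\le1$.

**Step 6: matching.** Take $\zeta_1\in C_c^\infty(\omega)$ equal to $1$ on $\omega'$. Consider a cylinder of width comparable to $h$, centred over a point of $\operatorname{supp}\zeta_1$, with $y_2-3h<y<y_2$. Rescale it to unit size and divide $v,w$ by $h^{1-M_2}$. Call the results $\bar v,\bar w$.

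Then $\bar v$ is bounded in $H^{k+2}$ and $|\nabla\bar v|\asymp1$. Since $I\le1$ and $\bar w$ vanishes on the top face,
$$\|\bar w\|_{W^{1,p}}\lesssim h^{M_3},\qquad M_3=\frac{pM_2-n}{\max(2,p)}.$$
Both $\bar v$ and $\bar v+\bar w$ solve the same equation, whose right side is bounded in $H^k\subset L^\infty$. The interior $C^{1,\alpha}$ estimate and interpolation make $\bar w$ small in $C^1_{\rm loc}$. So the equation is uniformly elliptic, and $\bar v+\bar w$ is bounded in $H^{k+2}_{\rm loc}$. The difference $\bar w$ then solves a homogeneous linear elliptic equation in divergence form, with coefficients bounded in $H^{k+1}_{\rm loc}$. Hence $\bar w=O(h^{M_3})$ in $H^{k+2}_{\rm loc}$.

Define
$$F'=\zeta_1\mu_v^{-1}\big(\mathcal Av-\mathcal A(v+\vartheta_{y_2}w)\big)\quad\text{for }y_1<y<y_2,$$
and $F'=0$ elsewhere. By (6) and the equation for $w$, it is supported in $\overline\omega\times[y_2-2h,y_2-h]$. Also $\|F'\|_{H^k}\lesssim h^{M_3-n}$, so $F'\in\mathcal F$ if $M_2$ is large.

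The map $F\mapsto F'$ is weakly continuous, because weak convergence of $F$ gives strong $W^{1,p}$ convergence of $v$ and $w$, and $C^1$ convergence of $\mu_v^{-1}$. The Schauder–Tychonoff theorem gives a fixed point. For that $F$, the function $v+\vartheta_{y_2}w$ is a solution near $K\cap\{y\le\ell\}$.

Finally, fix $\zeta\in C_c^\infty(O\cap\{y<2\ell\})$ equal to $1$ near $K\cap\{-\eta/2\le y\le\ell\}$, with $\operatorname{supp}\zeta\cap\{|y|\le\eta/2\}\subset\omega\times\mathbb R$. By (8), the functions $u+\zeta(v-u)+\vartheta_{y_2}w$ have the required properties as $\delta\to0$. ∎

**Proof of Theorem 2.** Let $Q$ be an open ball with $\overline Q\subset N$, and let $b\in\partial Q$. Let $T\Subset N$ be an open neighbourhood of $(\operatorname{supp}\mathcal Au\setminus Q)\cup\{b\}$. We first show that $u$ can be approximated outside $\overline Q$ by functions whose source is compactly supported in $T$.

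An inversion centred at $b$, followed by a rigid motion, maps $Q$ onto $\{y>0\}$. A conformal change of variables preserves the form of the equation, and multiplies the weight by a power of the conformal factor. Choose $r$ with $\overline B(b,2r)\subset T$. Let $O$ and $K$ be the images of $G\setminus\overline B(b,r)$ and $G\setminus T$. Extend the transformed weight from $\overline O$ to $\mathbb R^n$. The set $K\cap\{y\ge-\eta\}$ is compact for small $\eta$, because $\overline Q\subset G$. Finitely many applications of Lemma 3, with $t=0,\ell,2\ell,\dots$, give the approximation.

Call a compact set $S\subset N$ *movable* if the conclusion of the theorem holds for all $u$ with source compactly supported in some fixed neighbourhood of $S$. Finite subsets of $B$ are movable, and so are compact subsets of movable sets. By the preceding paragraph, if $S$ is movable and meets $\partial Q$, then $S\cup S'$ is movable for every compact $S'\subset Q$.

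Using chains of balls, we can therefore adjoin to a movable set a compact neighbourhood of any point in a component of $N$ that it meets. By compactness, every compact subset of $N$ is movable. ∎

## 3. Reduction to a local statement

Let $D$ be a bounded open set. Write $u_i^f$ for the $\gamma_i$-solution in $f+W_0^{1,p}(D)$, and put $E_i(f)=\int_D\gamma_i|\nabla u_i^f|^p$. This functional is differentiable, with
$$E_i'(f)\varphi=p\int_D\gamma_iJ(\nabla u_i^f)\cdot\nabla\varphi .$$

**Proposition 4.** *Suppose $\partial D$ is smooth near $x_0\in\partial D$, with $D$ on one side. If $E_1=E_2$ on $C_c^\infty(B_0)$ for a ball $B_0$ centred at $x_0$, then $\gamma_1=\gamma_2$ in $D$ near $x_0$.*

By a partition of unity and density, the hypothesis gives $E_1=E_2$ on $W_0^{1,p}(D\cup B_0)$.

**Proof of Theorem 1 from Proposition 4.** Apply the proposition with $D=\Omega$ at a point of $\Gamma$. After changing $\gamma_2$ outside $\Omega$, we have $\gamma_1=\gamma_2$ in a small ball $B$ about that point. Let $G=\Omega\cup B$. Let $W$ be the component containing $B$ of the interior of $\{x\in G:\gamma_1=\gamma_2\}$. For open $S\subset G$ and $f\in W_0^{1,p}(G)$, put
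$$m_i^S(f)=\min\Big\{\int_G\gamma_i|\nabla u|^p:\ u\in W_0^{1,p}(G),\ u=f\text{ a.e. in }S\Big\}.$$
This is the $p$-th power of a continuous seminorm. We claim that $m_1^W=m_2^W$.

Let $u\in W_0^{1,p}(G)$ have its $\gamma_1$-source compactly supported in $W$. Let $\varphi\in W_0^{1,p}(G)$ vanish on $W$, so that $\varphi\in W_0^{1,p}(\Omega)$. Theorem 2 approximates $u$ on $G\setminus W$ by functions $u_j$ with source in $B\setminus\overline\Omega$. Then
$$\int_\Omega\gamma_1|\nabla u_j|^p=E_1(u_j)=E_2(u_j)\le\int_\Omega\gamma_2|\nabla(u_j+\varphi)|^p .$$
The integrands agree on $W$. Cancelling that part and passing to the limit gives $\int_G\gamma_1|\nabla u|^p\le m_2^W(u)$.

Apply this to the minimizers for $m_1^{S_k}(f)$, where $S_k\Subset W$ exhaust $W$. By uniform convexity they converge strongly to the minimizer for $m_1^W(f)$. Hence $m_1^W\le m_2^W$, and symmetry proves the claim.

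If $W\ne G$, there is a ball $Q\subset W$ with $\overline Q\subset G$ that touches $\partial W$ at a point $x_0$. Minimizing over the values on $W\setminus Q$ gives $m_1^Q=m_2^Q$. Thus Proposition 4 applies to $D=G\setminus\overline Q$ at $x_0$. It follows that $x_0\in W$, a contradiction. ∎

It remains to prove Proposition 4. Take $x_0=0$, with inward normal $e_n$, and write $E=E_1=E_2$. Shrink $B_0$ so that $\partial D$ is smooth in $B_0$ and each weight has a solution without critical points in $B_0$. Such solutions are obtained from affine data on a small ball, by rescaling and $C^{1,\alpha}$ compactness.

**Lemma 5.** *Let $K\subset N\subset B_0$, with $K$ compact and $N$ open. Suppose every component of $N\setminus K$ contains a point outside $\overline D$. Then there are $U_j\in W_0^{1,p}(D\cup B_0)$ that are $\gamma_1$-solutions in $D$, with $\nabla U_j\to0$ in $L^p(D\setminus N)$ and $|\nabla U_j|\to\infty$ in measure on $K$.*

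*Proof.* Let $u_*$ be a $\gamma_1$-solution in $B_0$ without critical points, and let $\zeta\in C_c^\infty(N)$ equal $1$ near $K$. Apply Theorem 2 to $j\zeta u_*$, moving its source within $N\setminus K$ to $(N\setminus K)\setminus\overline D$. ∎

**Lemma 6.** *Let $f\in C_c^\infty(B_0)$ have nonzero tangential gradient at $0$, and let $h\in C_c^\infty(\mathbb R^n)$. For $0<\tau\le r^{3/2}$ put $\phi=\tau^{-1}(u_i^{f+\tau h(\cdot/r)}-u_i^f)$. As $r\to0$, the function $\phi(r\,\cdot)$ converges locally in $C^2$, up to the flattened boundary, to the bounded solution of*
$$\mathsf a(\nabla u_i^f(0)):D^2v=0\ \text{ in }\{x_n>0\},\qquad v=h\ \text{ on }\{x_n=0\}.$$
*The convergence is uniform in $\tau$ and over compact families of such $f,h$.*

*Proof.* Comparison gives $|\phi|\le\|h\|_\infty$. The data are bounded in $C^{1,1/2}$, so the perturbed solutions converge to $u_i^f$ in $C^1$ near $0$ and have no critical points there. Thus $\phi(r\,\cdot)$ solves a linear uniformly elliptic equation whose coefficients are locally bounded in $C^{1,\alpha}$ and converge to constants. Schauder estimates and uniqueness of bounded solutions in the half-space finish the proof. ∎

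## 4. Proof of Proposition 4 for $p>2$

Put
$$C(a,b)=\tfrac12(|a+b|^p+|a-b|^p)-|a|^p-|b|^p,\qquad C_*(a,b)=|a|^{p-2}\min(|a|,|b|)^2 .$$
The first term of $C$ is at least $(|a|^2+|b|^2)^{p/2}$. With Taylor's formula this gives
$$C(a,b)\asymp\max(|a|,|b|)^{p-2}\min(|a|,|b|)^2.$$
Up to constants, both $C$ and $C_*$ are increasing in $|b|$ and subadditive in $b$. Moreover,
$$C_*\lesssim C\lesssim C_*+|b|^p,\qquad C_*(a,b)\lesssim C_*(a',b)+|a-a'|^p.\tag{9}$$

The data determine
$$e(U;f,g)=\tfrac12\big(E(U+g)+E(U-g)\big)-E(U)-E(f)-E'(f)(g-f).$$
Write the competitors for $U\pm g$ as $u_i^U+\alpha\pm b$. For $i=1,2$ we get
$$e(U;f,g)=\min_{\alpha,b}\int_D\gamma_i\Big[R(\nabla u_i^U,\nabla\alpha)+R(\nabla u_i^f,\nabla b-\nabla u_i^f)+C(\nabla u_i^U+\nabla\alpha,\nabla b)\Big],\tag{10}$$
where $\alpha\in W_0^{1,p}(D)$ and $b\in g+W_0^{1,p}(D)$.

**Step 1: linearized solutions.** Fix $f\in C_c^\infty(B_0)$ equal to $x_1$ near $0$, and write $u_i=u_i^f$. Choose a small ball $B_1$ about $0$ such that neither $u_i$ has a critical point in $\overline D\cap 2B_1$. Put $D_1=D\cap B_1$. For $h_1,\dots,h_l\in C_c^\infty(B_0)$ set
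$$f_k=f+\tau h_k,\qquad u_{i,k}=u_i^{f_k},\qquad\phi_{i,k}=(u_{i,k}-u_i)/\tau .$$
The $\phi_{i,k}$ are bounded on $D$. Along a sequence $\tau\to0$ they converge in $C^2(\overline{D_1})$ to solutions $v_{i,k}$ of
$$L_iv:=\operatorname{div}(\gamma_iDJ(\nabla u_i)\nabla v)=0 .$$
We choose the $h_k$ with the following properties.

1. $h_1=f$, so that $v_{i,1}=u_i$.
2. For each $i$, the 2-jets of the $v_{i,k}$ at $0$, and hence at nearby points, span the hyperplane of jets annihilated by $L_i$. In particular, $n$ of the $v_{2,k}$ form a chart on $\overline D\cap 2B_2$ for some ball $B_2$ about $0$, with $2B_2\subset B_1$.
3. $h_l(0)=1$, and $|\phi_{2,l}|\le1/4$ on $D\setminus B_2$ for small $\tau$.

Property 2 follows from Lemma 6. Indeed, a linear change of variables reduces the limit equation to Laplace's equation. The boundary 2-jet of $h$ is arbitrary. Data vanishing near $0$ then prescribe $\partial_nv(0)$ and $\nabla'\partial_nv(0)$ freely, through the linearly independent kernels $|x'|^{-n}$ and $x'|x'|^{-n-2}$.

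Property 3 follows from Lemma 6 at a smaller scale, decay of the half-space solution at infinity, and comparison.

**Claim.** *For every $x\in D$ near $0$ there is $y\in\overline{D\cap B_2}$ such that $v_{1,k}(x)=v_{2,k}(y)$ for all $k$.*

Suppose this fails at $x$. Put $t_k=v_{1,k}(x)$ and $\mathbf t=(t_1,\dots,t_l)$, where $t_l>1/2$. By property 3 and compactness, there is $c\in(0,1/4)$ such that
$$|(\phi_{2,k})_{k=1}^l-\mathbf t|\ge2c\quad\text{on }D\tag{11}$$
for all small $\tau$ in our sequence. Fix a smooth function $\Theta$ supported in the ball $B(\mathbf t,c)\subset\mathbb R^l$, with $\Theta(\mathbf t)=1$. We also use the index $k=0$, with $h_0=0$ and $t_0=0$. Constants below are independent of $\varrho,\tau,\eta,j$.

**Step 2: a wire for $\gamma_1$.** Use a chart near $0$, extended across $\partial D$, whose first coordinate is $u_1$ and in which $D$ is the upper half-space. Let $\Delta$ be the closed $(n-1)$-disc of small radius $\varrho$ about $x$ in $\{u_1=u_1(x)\}$. Let $\Sigma$ be the union of $\Delta$ and the vertical segment from $x$ to a point just outside $\overline D$.

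A segment has zero $H^1$-capacity when $n\ge3$, and $v_{1,k}-t_k=O(\varrho)$ near $\Delta$. So there is a cutoff $\chi$, supported in $\frac12B_1$ and equal to $1$ near $\Sigma$, with
$$\int_D|\nabla(\chi(v_{1,k}-t_k))|^2\lesssim\varrho^n .$$
Let $T_\eta$ denote truncation to $[-\eta,\eta]$, and set
$$w_k=\tau\chi(t_k-\phi_{1,k})-\chi T_\eta(u_1-u_1(x)),\qquad g_k=f_k+w_k .$$
We extend $w_k$ to a Lipschitz function supported in $\frac12B_1$. Near $\Sigma$, the function $u_{1,k}+w_k$ equals the constant $u_1(x)+\tau t_k$. Choosing first $\tau$ and then $\eta$ small gives
$$\int_D(|\nabla w_k|^2+|\nabla w_k|^p)\lesssim\delta:=\tau^2\varrho^n .$$

Let $K\subset N$ be a closed and an open distance neighbourhood of $\Sigma$ in the chart, so small that every $u_{1,k}+w_k$ is constant on $N\cap D$. Both are strictly star-shaped about $x$. Hence $N\setminus K$ and $D\cap\operatorname{int}K$ are connected. Take $U_j$ from Lemma 5. Using $\alpha=0$ and $b=u_{1,k}+w_k$ in (10), we get, for all large $j$,
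$$e(U_j;f_k,g_k)\lesssim\delta,\qquad k=0,\dots,l.\tag{12}$$

**Step 3: a competitor for $\gamma_2$.** Let $(\alpha_k,b_k)$ attain these minima in (10) for $i=2$. Put $\tilde w_k=b_k-u_{2,k}$ and $a_0=\nabla u_2^{U_j}+\nabla\alpha_0$. By (1), (9) and (12),
$$\sum_k\int_D\big[R(\nabla u_{2,k},\nabla\tilde w_k)+C_*(a_0,\nabla b_k)\big]\lesssim\delta,\qquad\sum_k\int_{D_1}\tilde w_k^2\lesssim\delta.\tag{13}$$
The second bound uses Poincaré's inequality, since $\tilde w_k=0$ on $\partial D\cap(B_1\setminus\frac12B_1)$. Define
$$z=\tau\Theta\Big(\Big(\frac{b_k-b_0}\tau\Big)_{k=1}^l\Big),\qquad z_0=\tau\Theta\Big(\Big(\frac{g_k-g_0}\tau\Big)_{k=1}^l\Big).$$
Then $z\in z_0+W_0^{1,p}(D)$. The function $z_0$ is supported in $B_0$ and is independent of $j$. On $\partial D\cap B_1$ it equals $\tau$ in $N$ and, by (11), vanishes outside $\frac12B_1$. We show that
$$e(U_j;f,g_0+z_0)\lesssim\delta.\tag{14}$$

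Use $(\alpha_0,b_0+z)$ in (10). Since $|\nabla z|\lesssim\sum|\nabla b_k|$, (9), (12) and (13) reduce (14) to the bound $\int_D R(\nabla u_2,\nabla z)\lesssim\delta$. Put
$$X=\sum_k|\nabla u_{2,k}-\nabla u_2|,\qquad M=|\nabla u_2|+X.$$
By (11), $\nabla z=0$ almost everywhere outside $Z=\{\sum|\tilde w_k|\ge c'\tau\}$, for a fixed $c'>0$. Also $|\nabla z|\lesssim X+\sum|\nabla\tilde w_k|$, and $M\asymp|\nabla u_{2,k}|+X$ for each $k$. Young's inequality therefore gives
$$\int_DR(\nabla u_2,\nabla z)\lesssim\delta+\int_ZM^{p-2}X^2 .$$

On $D_1$ we have $M\lesssim1$ and $X\lesssim\tau$. So $Z\cap D_1$ contributes $O(\delta)$, by (13).

For the rest of $Z$, let $\psi$ be a fixed cutoff with values in $[0,1]$, equal to $0$ on $\frac12B_1$ and to $1$ outside $B_1$. Put
$$\theta=\psi\min\Big(1,\frac{\sum|\tilde w_k|}{c'\tau}\Big)\in W_0^{1,p}(D).$$
Test the difference of the equations for $u_{2,k}$ and $u_2$ with $\theta^p(u_{2,k}-u_2)$, and sum over $k$. As $|u_{2,k}-u_2|\lesssim\tau$, we obtain
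$$\int\theta^pM^{p-2}X^2\lesssim\sum_k\int\theta^{p-1}M^{p-2}X\big(|\nabla\tilde w_k|+1_{D_1}|\tilde w_k|\big).$$
Use $M^{p-2}\lesssim|\nabla u_{2,k}|^{p-2}+X^{p-2}$ and Young's inequality. By (13), the right side is at most half the left side plus $C\delta$. Since $\theta=1$ on $Z\setminus D_1$, this proves (14).

**Step 4: the contradiction.** Now evaluate (14) by (10) with $i=1$, and let $b^j$ be the second component of the minimizer. The $b^j$ are bounded in $W^{1,p}(D)$, and $\int C_*(\nabla U_j,\nabla b^j)$ is bounded by (9). Since $|\nabla U_j|\to\infty$ in measure on $K$, we get $\nabla b^j\to0$ in measure on $K\cap D$.

A weak limit $b$ is therefore constant on $D\cap\operatorname{int}K$. Its boundary values show that the constant is $u_1(x)+\tau$. Thus $b-u_1=\tau$ on $\Delta$.

On the other hand, $\int_{D_1}|\nabla(b-u_1)|^2\lesssim\delta$, and $b-u_1=0$ on $\partial D\cap(B_1\setminus\frac12B_1)$. The Poincaré and trace inequalities give $\tau^2\varrho^{n-1}\lesssim\tau^2\varrho^n$. This is false for small $\varrho$, and the claim follows.

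**Step 5: conclusion.** We finish by the Poisson embedding argument of [LLS] and the algebraic identity of [CF, LL]. By the claim and property 2, there is a local diffeomorphism $\Psi$ near $0$ in $\overline D$, fixing $\partial D$, with $v_{1,k}=v_{2,k}\circ\Psi$ for all $k$. In particular $u_1=u_2\circ\Psi$.

The pullback of $L_2$ annihilates every $v_{1,k}$, so it is a scalar multiple of $L_1$. Put $H=D\Psi\,D\Psi^T$ and $\xi=(\nabla u_2/|\nabla u_2|)\circ\Psi$. Comparing principal parts gives
$$H+(p-2)\frac{H\xi\otimes H\xi}{\xi\cdot H\xi}=\mu\big(I+(p-2)\xi\otimes\xi\big)$$
for a scalar function $\mu$. Applying this to $\xi$ gives $H\xi=\mu\xi$, and then $H=\mu I$. By Liouville's theorem, $\Psi$ is the identity.

Hence $u_1=u_2$ and $v_{1,k}=v_{2,k}$ near $0$. The two linearized equations give $\nabla(\gamma_2/\gamma_1)\cdot DJ(\nabla u_1)\nabla v_{1,k}=0$ for all $k$, so $\gamma_2/\gamma_1$ is constant. The linearized boundary fluxes agree and, by property 2, do not all vanish. The constant is therefore $1$. ∎

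## 5. Proof of Proposition 4 for $p<2$

**Step 1: short gradient lines.** Let $\rho$ be a local defining function of $D$, positive inside, with $\nabla\rho(0)=e_n$. Let $\zeta_1\in C_c^\infty(B_0)$ equal $1$ near $0$. Let $0\le\zeta_2\in C_c^\infty(\mathbb R^n\setminus\{0\})$ be not identically zero on $\{x_n=0\}$. For unit vectors $e\perp e_n$ put
$$f_e(x)=(e\cdot x)\big(\zeta_1(x)-r^{1/2}\zeta_2(x/r)\big).$$
The function $e\mapsto\partial_nu_1^{f_e}(0)$ is continuous and odd on the connected sphere $\mathbb S^{n-2}$. It vanishes at some $e_r$, and $e_r\to e$ along a sequence $r\to0$.

Apply Lemma 6 with $\tau=r^{3/2}$. The limit solves $\Delta v+(p-2)\partial_e^2v=0$ with data $-(e\cdot x)\zeta_2$. By the Poisson formula, $\partial_e\partial_nv(0)$ is the integral of these data against $e\cdot x'$ times a positive kernel. It is therefore negative, and $\partial_{e_r}\partial_nu_1^{f_{e_r}}(0)\to-\infty$.

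Fix $f=f_{e_r}$ with $r$ small, and write $u_i=u_i^f$ and $\sigma_i=\gamma_iJ(\nabla u_i)$. For $i=1$ we have shown that
$$\nabla u_i(0)=e_r,\qquad(\sigma_i\cdot\nabla\rho)(0)=0,\qquad\partial_{e_r}(\sigma_i\cdot\nabla\rho)(0)<0 .$$
The boundary values and normal fluxes agree, so this also holds for $i=2$.

Let $B_1$ be a ball about $0$ such that neither $u_i$ has a critical point in $\overline{D\cap B_1}$. Extend $u_i$ across $\partial D$ with the same regularity. Near $0$, the function $\rho$ is strictly concave along the gradient lines of $u_i$. Hence each point of $D$ near $0$ lies on a short gradient arc in $B_1$ that enters and leaves $D$ transversally.

Fix an entry point close to $0$. Near it, choose coordinates $z\in\mathbb R^{n-1}$ on $\partial D$ in which the common flux measure is $dz$. Let $\Psi_i(t,z)$ be the point with $u_i=t$ on the $\gamma_i$-arc starting at $z$. Since $\sigma_i$ is divergence free and orthogonal to the level sets,
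$$\Psi_i^*(\gamma_i|\nabla u_i|^pdx)=dt\,dz,\qquad\Psi_i^*(|\nabla u_i|^2|dx|^2)=dt^2+g_i(t,z),\tag{15}$$
where $g_i$ is a metric in the $z$ variables.

For a small Lipschitz domain $\omega$ of entry points, let $T_i\subset D$ be the tube formed by their $\gamma_i$-arcs. Its *ends* are $\Gamma_i=\overline{T_i}\cap\partial D$. Let $E_{T_i}(\varphi)$ be the minimum of $\int_{T_i}\gamma_i|\nabla b|^p$ subject only to $b=\varphi$ on $\Gamma_i$.

**Step 2: the tubes have the same ends and energies.** In the coordinates $\Psi_1$, let $\chi_j=(1-j\operatorname{dist}(z,\omega))_+$. Extend it by zero in $D$, and then to a Lipschitz function supported in $B_0$.

Let $K_j$ be the union of the closed $\gamma_1$-arcs with $\operatorname{dist}(z,\partial\omega)\le1/j$. Let $N_j$ be the union of those with $\operatorname{dist}(z,\partial\omega)<2/j$, slightly prolonged beyond $\overline D$. For $p<2$ we have $R(a,b)\lesssim|b|^p$, and $R(a,b)\to0$ as $|a|\to\infty$. Lemma 5 therefore gives $\gamma_1$-solutions $U_j$ with
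$$\|\nabla U_j\|_{L^p(D\setminus N_j)}\to0,\qquad\int_DR(\nabla U_j,\nabla\chi_j)\to0 .$$
The data determine
$$\mathcal B_j(\varphi):=E(U_j+\varphi)-E(U_j)-E'(U_j)\varphi=\min_{b\in\varphi+W_0^{1,p}(D)}\int_D\gamma_iR(\nabla u_i^{U_j},\nabla b),$$
for $i=1,2$. In particular, $\mathcal B_j(\chi_j)\to0$.

*Lower bounds from $\gamma_1$.* Let $\varphi$ be Lipschitz and supported in $B_1$, let $s\in\mathbb R$, and let $\nu$ be the outward normal. We have
$$\liminf\mathcal B_j(\varphi\chi_j)\ge E_{T_1}(\varphi),\tag{16}$$
$$\liminf\mathcal B_j\big(\pm(f+s\varphi\chi_j)\big)\ge E(f)+ps\int_{\Gamma_1}\varphi\,\sigma_1\cdot\nu.\tag{17}$$
To prove these, discard $N_j$ and use $R(a,b)\ge(1-\delta)|b|^p-C_\delta|a|^p$. This reduces both to lower bounds for $\int_{D\setminus N_j}\gamma_1|\nabla b|^p$. Weak lower semicontinuity on thinner tubes gives (16). For (17), use the tangent-plane inequality for $|\cdot|^p$ at $\pm\nabla u_1$ and integrate the linear term by parts. There is no lateral boundary term, because $N_j\cap D$ is a union of complete arcs. Also $|N_j\cap D|\to0$.

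*Upper bounds from $\gamma_2$.* Put $a_j=\nabla u_2^{U_j}$. Use $\pm u_2$ as competitors in (17) with $s=0$, and average. By concavity of $t\mapsto t^{p/2}$,
$$\liminf\int_D\gamma_2\big[(|a_j|^2+|\nabla u_2|^2)^{p/2}-|a_j|^p\big]\ge\int_D\gamma_2|\nabla u_2|^p .$$
The bracket equals $|\nabla u_2|^p$ when $a_j=0$, and it is strictly decreasing in $|a_j|$ where $\nabla u_2\neq0$. Hence
$$a_j\to0\quad\text{in measure on }\{\nabla u_2\ne0\}.\tag{18}$$

Let $\tilde\chi_j$ be the $\gamma_2$-minimizer for $\mathcal B_j(\chi_j)$. Truncation shows that $0\le\tilde\chi_j\le1$, and we have $\int_DR(a_j,\nabla\tilde\chi_j)\to0$. Pass to a weak-$*$ limit $\chi$ in $L^\infty(D)$. Use the competitor $u_2+s\varphi\tilde\chi_j$. By (2), (18) and dominated convergence,
$$\mathcal B_j(f+s\varphi\chi_j)\le\int_D\gamma_2|\nabla u_2+s\tilde\chi_j\nabla\varphi|^p+o(1)\le E(f)+ps\int_D\chi\,\sigma_2\cdot\nabla\varphi+C|s|^p+o(1).$$
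Compare with (17) and let $s\to0$ from both sides. This gives
$$\int_D\chi\,\sigma_2\cdot\nabla\varphi=\int_{\Gamma_1}\varphi\,\sigma_2\cdot\nu .$$

In the coordinates $\Psi_2$ the left side is $\iint\chi\,\partial_t\varphi\,dt\,dz$. So, on almost every $\gamma_2$-arc near $T_2$, the function $\chi$ is constant and equals $1_{\Gamma_1}$ at both endpoints. Thus $\chi=1_{T_2}$ near $\overline{T_2}$, and $\Gamma_2\subset\Gamma_1$. Shrinking $\omega$ to a point shows that arcs with the same entry point have the same exit point. Both tubes therefore have the same coordinate domain
$$\mathcal T_\omega=\{z\in\omega,\ t_-(z)<t<t_+(z)\}.$$

For Lipschitz $\varphi$ supported near $\overline{T_2}$, use the competitor $\varphi\tilde\chi_j$ in (16). Since $\tilde\chi_j^p\le\tilde\chi_j$, the same argument gives
$$E_{T_1}(\varphi)\le\int_D\gamma_2\chi|\nabla\varphi|^p=\int_{T_2}\gamma_2|\nabla\varphi|^p .$$
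By density, $E_{T_1}\le E_{T_2}$. Interchanging the weights gives $E_{T_1}=E_{T_2}$.

**Step 3: linearization.** By (15), the minima of
$$\int_{\mathcal T_\omega}\big(w_t^2+g_i^{-1}(\nabla_zw,\nabla_zw)\big)^{p/2}dt\,dz$$
with prescribed end values agree for $i=1,2$. Put $w=t+\tau v$, with fixed Lipschitz end values for $v$. Subtract $\int(1+p\tau v_t)$, which depends only on those values, and divide by $p\tau^2/2$.

The resulting integrands are convex and, by (1), uniformly coercive in $L^p$. As $\tau\to0$ they converge locally uniformly to the integrand of
$$\mathcal Q_i(v)=\int_{\mathcal T_\omega}\big[(p-1)v_t^2+g_i^{-1}(\nabla_zv,\nabla_zv)\big]\,dt\,dz .$$
Lipschitz competitors and weak lower semicontinuity show that the minima converge. So $\mathcal Q_1$ and $\mathcal Q_2$ have the same minima, for every $\omega$ and all such end values.

**Step 4: reduction to a string.** Fix an entry point and a direction. After an affine change of $z$, these are $z=0$ and $\partial_{z_1}$. Write $z=(z_1,z'')$ and
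$$\mu_i(t)=1/g_i(t,0)(\partial_{z_1},\partial_{z_1}).$$
Thus $\mu_i(t)$ is the minimum of $g_i^{-1}(t,0)(\xi,\xi)$ over covectors with $\xi_1=1$.

Fix $c>0$. Let $\omega$ consist of two cubes of side $r$ centred at $(\pm r,0)$, joined by the neck
$$\{|z_1|\le r/2,\ |z''|_\infty<\delta/2\},\qquad\delta^{n-2}=cr^n .$$
Note that $\delta/r\to0$ as $r\to0$. Let $T$ denote truncation to $[-1,1]$. Prescribe $v=T(2z_1/r)$ at $t=t_-(z)$ and $v=0$ at $t=t_+(z)$. We claim that
$$r^{1-n}\min\mathcal Q_i\longrightarrow\min_\alpha\int_{t_-(0)}^{t_+(0)}\big[2(p-1)\alpha'^2+4c\mu_i\alpha^2\big]\,dt,\tag{19}$$
where $\alpha$ has end values $1$ and $0$.

For the upper bound, take
$$v=\alpha(t)\big[T(2z_1/r)+2\zeta(z_1/r)\,k(t)\cdot z''/r\big].$$
Here $\alpha$ is constant near the endpoints, $k$ is smooth and compactly supported in the open interval, and $\zeta\in C_c^\infty(-\frac12,\frac12)$. First let $r\to0$. Then let $\zeta$ approach $1$, let $(1,k)$ approach the minimizing covector, and let $\alpha$ approach the minimizer.

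For the lower bound, let $\alpha_\pm(t)$ be the means of the minimizer $v$ over the two cubes. The cubes contribute at least $r^{n-1}(p-1)\int(\alpha_+'^2+\alpha_-'^2)\,dt$. We integrate over the common $t$-interval, at whose endpoints $\alpha_\pm$ are within $O(\sqrt r)$ of the prescribed values.

By Cauchy–Schwarz, the neck contributes at least $(1-o(1))cr^{n-1}\int\mu_i(\beta_+-\beta_-)^2dt$, where $\beta_\pm(t)$ are the means over its two mouths. The trace and Poincaré inequalities on cubes of dyadic sizes between $\delta$ and $r$ give
$$\int|\alpha_\pm-\beta_\pm|^2dt\lesssim\delta^{3-n}\log(r/\delta)\,\mathcal Q_i(v)\lesssim(\delta/r)\log(r/\delta)\to0 .$$
Pass to weak limits and put $\alpha=(\alpha_+-\alpha_-)/2$. This proves (19).

**Step 5: conclusion.** The right sides of (19) agree for $i=1,2$ and all $c>0$. Krein's theorem gives $\mu_1=\mu_2$. Since the entry point and direction were arbitrary, $g_1=g_2$.

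By (15), $\Psi_2\circ\Psi_1^{-1}$ is conformal. It fixes the entry patch and preserves its sides, so it is the identity. Thus $u_1=u_2$ on the tube, and the first identity in (15) gives $\gamma_1=\gamma_2$ there. These tubes cover a neighbourhood of $0$ in $D$. This proves Proposition 4, and with it Theorem 1. ∎

## References

[A] *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, as cited in arXiv:2610.25314.

[Br] T. Brander, Calderón problem for the $p$-Laplacian: first order derivative of conductivity on the boundary, *Proc. Amer. Math. Soc.* 144 (2016).

[CF] C. Cârstea and A. Feizmohammadi, Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation, *Forum Math. Sigma* 13 (2025), e147.

[DB] E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, *Nonlinear Anal.* 7 (1983).

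[GKS] C.-Y. Guo, M. Kar and M. Salo, Inverse problems for $p$-Laplace type equations under monotonicity assumptions, *Rend. Istit. Mat. Univ. Trieste* 48 (2016).

[KW] S. Kotani and S. Watanabe, Krein's spectral theory of strings and generalized diffusion processes, in *Lecture Notes in Math.* 923, Springer, 1982.

[La] J. Lamperti, On the isometries of certain function-spaces, *Pacific J. Math.* 8 (1958).

[Li] G. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, *Nonlinear Anal.* 12 (1988).

[LL] C.-L. Lin and Y.-H. Lin, A rigidity result for the weighted $p$-Laplace equation in higher dimensions, arXiv:2610.05866.

[LLS] M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding approach to the Calderón problem, *Math. Ann.* 377 (2020).

[SZ] M. Salo and X. Zhong, An inverse problem for the $p$-Laplacian: boundary determination, *SIAM J. Math. Anal.* 44 (2012).

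[To] P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, *J. Differential Equations* 51 (1984).

[U] *On an inverse boundary value problem for the weighted $p$-Laplace equation*, arXiv:2612.07881.

[Wo] T. Wolff, Gap series constructions for the $p$-Laplacian, *J. Anal. Math.* 102 (2007).
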